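\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=24mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}

\title{Planar empires that merge at a bounded rate never percolate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tile the plane by squares, triangles, hexagons or Poisson--Voronoi cells, and call the tiles ``empires''. Let any two adjacent empires merge at rate $1$, regardless of their sizes and of the length of their common border. Aldous asked whether an infinite empire appears in finite time. A heuristic argument and simulations by Aldous, Ong and Zhou suggested that it does.

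We show that it does not. More generally, no bounded merging rate produces an infinite empire on a one-ended parabolic planar graph. On the three regular tilings the radius of an empire has an exponential tail at every time. By contrast, on the square tiling a rate that grows like any positive power of the areas forces an infinite empire in finite time. The main estimate says that in time $t$ the vertex modulus of a planar annulus grows in expectation by at most a factor $e^{c(1+t)}$, where $c$ is an absolute constant.
\end{abstract}

\section{Introduction and statement of the main results}

\subsection{Introduction to the empire model}

The empire model was proposed by D.\ Aldous, J.\ R.\ Ong and W.\ Zhou \cite{AOZ} as a planar counterpart of mean-field coagulation. At time $0$ the plane is divided into polygons, called \textbf{empires}. Two empires are \textbf{adjacent} if they share a border of positive length. Any two adjacent empires $C$ and $D$ merge into $C\cup D$ at a prescribed rate $r(C,D)$. The model \textbf{percolates} if an infinite empire is present at some finite time.

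Aldous's list of open problems \cite{Ald} asks for conditions on $r$ that imply or exclude percolation, starting from a regular tiling or a Poisson--Voronoi tessellation. It singles out one question: \emph{does the model with $r\equiv1$ percolate?} To put this question in context, consider three regimes.
\begin{enumerate}
\item If $r(C,D)$ is the length of the common border, then every piece of border has its own clock. On a regular tiling this is bond percolation, and the model percolates.
\item If $r(C,D)$ grows like a small power of the areas, then large neighbours still merge quickly. One may hope that the times needed to pass from one length scale to the next are summable.
\item If $r$ is bounded, then two large neighbours need a time of order one to merge. However, a large empire has many small neighbours, so its total merging rate is unbounded, and it might reach infinity by absorbing them.
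\end{enumerate}
In \cite{AOZ} one simple condition is given for percolation and one for its absence. The case $r\equiv1$ lies in the gap between them, and a non-rigorous argument together with simulations pointed towards percolation. We are not aware of an earlier rigorous answer. Here we prove that percolation never occurs in regime 3, and that it does occur in regime 2 on the square tiling.

Our strategy bears some resemblance to R.\ Graf's analysis of forest fires on trees \cite{Graf}. There a non-monotone cluster process is followed past a time at which it is reset, by using that the reset configuration needs a positive time before it can percolate (\cite{Graf}, Proposition 1). This is the phenomenon of self-destructive percolation, introduced by J.\ van den Berg and R.\ Brouwer \cite{BB}. Moreover, the reach of a cluster is bounded by charging a fixed factor to each vertex of a path (\cite{Graf}, Lemma 5). Both ideas have loose analogues here. Our reset is the contraction of every empire to a single vertex. The new point is that the waiting time after this reset is an absolute constant, whatever has happened before, so that the step can be repeated indefinitely.

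Two geometric ideas make this possible. The first is the representation of a planar graph by a tiling with squares, due to O.\ Schramm \cite{Sch} and to J.\ Cannon, W.\ Floyd and W.\ Parry \cite{CFP}, with roots in \cite{BSST}. The second is the induction over scales by which R.\ Peled \cite{Pel} showed that independent site percolation with a small universal parameter has no long connections in circle packings. Lemmas \ref{lem tiling} and \ref{lem witness} are the versions of these ideas that we need, and we prove both. The independence used in \cite{Pel} is not available here; Lemma \ref{lem coalescence} takes its place.

\subsection{Merging processes and the vertex modulus}

All graphs are simple and locally finite. We identify a tessellation with its adjacency graph $G=(V,E)$, and we record each merger by opening one edge between the two empires. For $\omega\subset E$, the \textbf{clusters} of $\omega$ are the connected components of $(V,\omega)$, singletons included. We write $G/\omega$ for the simple graph whose vertices are these clusters, two of them being adjacent if an edge of $G$ joins them.

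\begin{defn}
Let $T_e\in(0,\infty]$, $e\in E$, be stopping times of some filtration and put $\omega_t:=\{e:T_e\le t\}$. We call $(\omega_t)_{t\ge0}$ a \textbf{merging process} on $G$ if the following hold.
\begin{description}[leftmargin=2.4cm,style=sameline,font=\normalfont]
\item[{[SINGLE]}] Almost surely no two edges open at the same finite time.
\item[{[RATES]}] For each edge $e$ there is a progressively measurable process $\lambda_t(e)\ge0$ such that $1_{\{e\in\omega_t\}}-\int_0^t\lambda_s(e)\,ds$ is a martingale. It vanishes whenever the endpoints of $e$ lie in the same cluster of $\omega_t$.
\end{description}
For distinct clusters $C,D$ of $\omega_t$, let $\lambda_t(C,D)$ be the sum of $\lambda_t(e)$ over the edges joining them. The process is \textbf{slow} if always $\lambda_t(C,D)\le1$.

A \textbf{rate function} is a symmetric function $r\ge0$ on pairs of disjoint, adjacent, finite connected vertex sets. An \textbf{empire process} with rate function $r$ is a merging process such that $\lambda_t(C,D)=r(C,D)$ for adjacent finite clusters and $\lambda_t(C,D)\le\sup r$ for all pairs of clusters.
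\end{defn}

An empire process with bounded $r$ becomes slow after a linear change of time. A slow process need not be Markovian or have any symmetry.

\begin{defn}
Let $H$ be a finite connected graph and let $A,B$ be non-empty sets of its vertices. Let $H^+$ be obtained from $H$ by adding a vertex $a$ joined to all of $A$ and a vertex $b$ joined to all of $B$. The triple $(H,A,B)$ is \textbf{annular} if $H^+$ is planar.

Let $\Gamma$ be the set of self-avoiding paths in $H$ from $A$ to $B$. A function $\rho\ge0$ on the vertices of $H$ is \textbf{admissible} if $\sum_{v\in\gamma}\rho(v)\ge1$ for all $\gamma\in\Gamma$, endpoints included. The \textbf{modulus} is
\[
\Mod(H,A,B):=\min\Bigl\{\sum_v\rho(v)^2:\rho\text{ admissible}\Bigr\},
\]
and the unique minimizer is called \textbf{extremal}.
\end{defn}

Contracting edges preserves planarity. So if $(H,A,B)$ is annular and $\omega\subset E(H)$, then $H/\omega$, the set of clusters meeting $A$ and the set of clusters meeting $B$ form an annular triple. We denote its modulus by $\Mod(\omega)$. We write $A\leftrightarrow B$ if some cluster meets both $A$ and $B$; in that case $\Mod(\omega)\ge1$.

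An infinite connected graph is \textbf{one-ended} if removing a finite vertex set always leaves exactly one infinite component. It is \textbf{parabolic} if for every vertex $o$ and every $\epsilon>0$ there is a finitely supported $\rho\ge0$ with $\sum_v\rho(v)^2<\epsilon$ whose sum along each infinite self-avoiding path from $o$ is at least $1$. This is parabolicity in the sense of vertex extremal length \cite{HS}. Every recurrent graph has this property.

\subsection{Statement of the main results}

\begin{thm}\label{thm finite}
Let $G$ be a one-ended parabolic planar graph.
\begin{enumerate}[label=(\roman*)]
\item In every slow merging process on $G$, almost surely all clusters are finite at all times.
\item For every bounded rate function there exists an empire process on $G$.
\end{enumerate}
\end{thm}

Part (i) applies to every version of the process, so we do not need uniqueness in law, and we do not address it. The theorem rests on the following finite-volume inequality, in which nothing depends on the vertex degrees.

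\begin{prop}\label{prop modulus}
There is an absolute constant $c_0$ such that for every annular triple $(H,A,B)$, every slow merging process on $H$ and every $t\ge0$,
\[
\Prob[A\leftrightarrow B\text{ in }\omega_t]\le\Ex[\Mod(\omega_t)]\le e^{c_0(1+t)}\Mod(H,A,B).
\]
\end{prop}

On lattices the process does not even become critical. Let $\mb L$ be the triangular lattice, realized on $\mb Z^2$ with edges in the directions $(1,0)$, $(0,1)$ and $(1,1)$. The adjacency graphs of the three regular tilings are isomorphic to subgraphs of $\mb L$. Let $|x|$ denote the maximum norm of a point $x$, and let $R_t(x)$ be the supremum of $|y-x|$ over all $y$ in the cluster of $x$ in $\omega_t$.

\begin{thm}\label{thm decay}
For every $t\ge0$ there are constants $c_1,c_2>0$ such that every slow merging process on a subgraph of $\mb L$ satisfies
\[
\Prob[R_t(x)\ge n]\le c_1e^{-c_2n}\qquad\text{for all vertices }x\text{ and all }n\ge0.
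\]
\end{thm}

Finally, boundedness of $r$ cannot be relaxed to any power of the areas.

\begin{thm}\label{thm power}
For every $\alpha>0$ there is $T<\infty$ such that every empire process on the square lattice with $r(C,D)\ge\min(|C|,|D|)^\alpha$ almost surely has an infinite cluster at time $T$.
\end{thm}

We do not construct infinite-volume processes with unbounded rates; Theorem \ref{thm power} says that none of them can reach time $T$ with finite empires only. In this sense, on the square tiling, the rate functions $\min(|C|,|D|)^\alpha$, $(|C|+|D|)^\alpha$ and $(|C||D|)^\alpha$ lead to percolation if and only if $\alpha>0$. The three theorems are proved in Sections \ref{sec finite}, \ref{sec decay} and \ref{sec power}. We first deduce the answer to Aldous's question.

\subsection{Interpretation in terms of tessellations}

\begin{cor}\label{cor aldous}
Start from the square, triangular or hexagonal tiling, or from almost any realization of the Poisson--Voronoi tessellation. For every bounded rate function, in particular for $r\equiv1$, an empire process exists, and almost surely it never contains an infinite empire.
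\end{cor}

\begin{proof}[Proof of Corollary \ref{cor aldous} given Theorem \ref{thm finite}]
These tessellations are locally finite and their cells are bounded convex polygons. Hence their adjacency graphs are planar and one-ended, and only parabolicity has to be checked. In each case
\begin{equation}\label{eq cells}
\sup_{x\in\mb Z^2}\Ex\Bigl[\sum_{Q:\,Q\cap(x+[0,1]^2)\ne\emptyset}\diam(Q)^2\Bigr]<\infty,
\end{equation}
where $Q$ runs over the cells. For the Poisson--Voronoi tessellation this holds because the diameter of the typical cell has all moments.

For $R\ge2$ let $f_R(y):=\min\{1,\log^+|y|/\log R\}$, and let $\rho_R(Q)$ be twice the oscillation of $f_R$ on $Q$. Then $\rho_R$ is finitely supported. Fix a cell $o$. For large $R$ we have $f_R\le1/2$ on $o$, so the sum of $\rho_R$ along any infinite self-avoiding path from $o$ is at least $1$. If $y_Q$ is a point of $Q$ of minimal norm, then
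\[
\rho_R(Q)\le\frac{2\diam(Q)}{\max(1,|y_Q|)\log R}\,1_{\{|y_Q|\le R\}}.
\]
Grouping the cells by the unit square containing $y_Q$ and using (\ref{eq cells}) gives $\Ex[\sum_Q\rho_R(Q)^2]=O(1/\log R)$. By Fatou's lemma, $\liminf_{R\to\infty}\sum_Q\rho_R(Q)^2=0$ almost surely, with $R$ running through the integers.
\end{proof}

\section{Proof of Theorem \ref{thm finite}}\label{sec finite}

The plan is as follows. We draw the graph as a family of non-overlapping squares whose side lengths are the extremal function. Every path that is long compared with its squares contains a ``witness set'' from a small list, and a given set is unlikely to merge into one cluster in a short time $\delta$. Hence at time $\delta$ a cluster is typically not much bigger than its largest square, and the modulus has grown by a bounded factor. We then contract the clusters, draw a new family of squares and start again.

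\subsection{Properties of slow merging processes}

\begin{lem}\label{lem closure}
Let $(\omega_t)$ be a slow merging process on $G$.
\begin{enumerate}[label=(\roman*)]
\item For every subgraph $H$ of $G$, the process $(\omega_t\cap E(H))$ is a slow merging process on $H$. Also, $(\omega_t)$ is a slow merging process on every graph containing $G$.
\item Let $G$ be finite and let $\Prob[\omega_s=\xi]>0$. Call an edge $\{C,D\}$ of $G/\xi$ open at time $t$ if $\omega_{s+t}$ contains an edge between $C$ and $D$. Conditionally on $\{\omega_s=\xi\}$, this defines a slow merging process on $G/\xi$, whose clusters correspond to those of $\omega_{s+t}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Two clusters of the restricted process lie either in the same cluster of $\omega_t$ or in two distinct ones. The total rate of the edges between them is $0$ in the first case and at most $1$ in the second. For the other statement, give rate $0$ to all new edges.

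(ii) By [SINGLE] and [RATES], at most one edge between $C$ and $D$ ever opens. So the rate of $\{C,D\}$ is the sum of the rates of these edges, and the total rate between two clusters is unchanged. Conditioning on an event known at time $s$ preserves the martingale property after time $s$.
\end{proof}

\begin{lem}\label{lem coalescence}
Consider a slow merging process on a finite planar graph $H$. For every non-empty vertex set $S$,
\[
\Prob[S\text{ lies in a single cluster of }\omega_t]\le(1-e^{-3t})^{|S|-1}.
\]
\end{lem}

\begin{proof}
Let $N_s$ be the number of clusters of $\omega_s$ that meet $S$. It changes only when two of these clusters merge, and then it drops by one. They span a subgraph of the simple planar graph $H/\omega_s$, which by Euler's formula has at most $3(N_s-1)$ edges. Thus $N_s$ drops at rate at most $3(N_s-1)$.

Put $q(s):=1-e^{-3(t-s)}$, so that $q'=-3(1-q)$. For $n\ge2$,
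\[
\frac{d}{ds}q^{n-1}+3(n-1)(q^{n-2}-q^{n-1})=0.
\]
Hence $q(s)^{N_s-1}$, $0\le s\le t$, is a supermartingale, with the convention $0^0=1$. Its initial value is $(1-e^{-3t})^{|S|-1}$ and its final value is $1_{\{N_t=1\}}$.
\end{proof}

\subsection{Square tilings and witness sets}

In this subsection we fix an annular triple $(H,A,B)$ with vertex set $V$, modulus $m>0$ and extremal function $\rho$. Let $X:=(\mb R/m\mb Z)\times\mb R$, equipped with Lebesgue measure and with the metric $d$ given by the maximum of the two coordinate distances. Let $U(x,s)$ be the closed ball of radius $s$ around $x$. It has area at most $4s^2$, and for $k\in\mb N$ it can be covered by $k^2$ balls of radius $s/k$.

\begin{lem}\label{lem tiling}
There are weights $\mu(\gamma)\ge0$, $\gamma\in\Gamma$, with
\begin{equation}\label{eq mu}
\rho(v)=\sum_{\gamma\ni v}\mu(\gamma),\qquad v\in V.
\end{equation}
Moreover, there are non-empty closed sets $Q_v=J_v\times I_v\subset X$, $v\in V$, such that:
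\begin{enumerate}[label=(\alph*)]
\item $J_v$ is an arc and $I_v$ is an interval, both of length $\rho(v)$;
\item $Q_u\cap Q_v$ has area zero for $u\ne v$;
\item $Q_u\cap Q_v\ne\emptyset$ whenever $u$ and $v$ are adjacent;
\item $\min I_v=0$ for $v\in A$ and $\max I_v\ge1$ for $v\in B$.
\end{enumerate}
An arc may be a single point or the whole circle.
\end{lem}

\begin{proof}
\emph{Step 1: The weights.} Minimize $\frac12\sum_v\rho(v)^2$ over $\mb R^V$ under the linear constraints $\sum_{v\in\gamma}\rho(v)\ge1$. The Karush--Kuhn--Tucker conditions provide multipliers $\mu\ge0$ satisfying (\ref{eq mu}), with $\mu(\gamma)>0$ only if $\sum_{v\in\gamma}\rho(v)=1$. This minimizer is non-negative, so it is the extremal function. Furthermore,
\[
\sum_\gamma\mu(\gamma)=\sum_\gamma\mu(\gamma)\sum_{v\in\gamma}\rho(v)=\sum_v\rho(v)^2=m.
\]

\emph{Step 2: The vertical coordinate.} Let $h(v)$ be the minimal sum of $\rho$ along a path from $A$ to $v$, endpoints included, and put $I_v:=[h(v)-\rho(v),h(v)]$. Property (d) is immediate. For adjacent $u,v$ we have $h(v)-\rho(v)\le h(u)$ and $h(u)-\rho(u)\le h(v)$, so $I_u\cap I_v\ne\emptyset$. In particular, the intervals along any path in $\Gamma$ cover $[0,1]$.

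\emph{Step 3: The horizontal coordinate.} Extend each $\gamma\in\Gamma$ to a path from $a$ to $b$ in $H^+$, and send the amount $\mu(\gamma)$ along it. This gives an antisymmetric function $\theta$ on the directed edges of $H^+$. Its net outflow is $m$ at $a$, $-m$ at $b$ and $0$ elsewhere. By (\ref{eq mu}), the sum of $|\theta|$ over the edges leaving $v\in V$ is at most $2\rho(v)$.

Embed the connected graph $H^+$ in the sphere. All net outflows vanish modulo $m$. Hence there is a function $g$ from the faces to $\mb R/m\mb Z$ which increases by $\theta(e)$ when a directed edge $e$ is crossed from right to left. Let $c_e$ be the curve in $\mb R/m\mb Z$ that starts at the value of $g$ on the right of $e$ and moves monotonically by $\theta(e)$. Reversing $e$ reverses $c_e$.

Taken in counterclockwise order, the curves of the edges leaving a vertex form a loop. Its winding number is $1$ at $a$, $-1$ at $b$ and $0$ at each $v\in V$. For $v\in V$ the loop has length at most $2\rho(v)$, so its image $J_v$ is an arc of length at most $\rho(v)$. If $e$ joins $u$ and $v$, then both $J_u$ and $J_v$ contain the image of $c_e$. Together with Step 2 this proves (c).

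\emph{Step 4: Comparing areas.} Let $x\in\mb R/m\mb Z$ not be a value of $g$, and let $n_x(e)$ be the signed number of passages of $c_e$ through $x$. By the winding numbers above, $n_x$ is a unit flow from $a$ to $b$. So $a$ and $b$ are joined by a path on whose edges $n_x\ne0$. Its interior is a path in $\Gamma$, all of whose vertices $v$ satisfy $x\in J_v$. By Step 2, the sets $Q_v$ therefore cover $\{x\}\times[0,1]$. Consequently
\[
m\le\operatorname{area}\Bigl(\bigcup_vQ_v\Bigr)\le\sum_v\operatorname{area}(Q_v)\le\sum_v\rho(v)^2=m.
\]
Equality holds throughout, which gives (a) and (b).
\end{proof}

Choose points $z_v\in Q_v$. Since $Q_v$ has diameter at most $\rho(v)$, property (c) yields
\begin{equation}\label{eq step}
d(z_u,z_v)\le\rho(u)+\rho(v)\qquad\text{for adjacent }u,v.
\end{equation}
For $x\in X$ and $\ell>0$, an \textbf{$(x,\ell)$-path} is a path $v_0,\ldots,v_n$ in $H$ with $\rho(v_i)\le\ell$ for all $i$, $d(z_{v_0},x)\le\ell$ and $d(z_{v_n},x)\ge4\ell$. Put $\kappa:=10^{-10}$.

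\begin{lem}\label{lem witness}
For all $x\in X$ and $\ell>0$ there is a family $\mc S(x,\ell)$ of non-empty subsets of $V$ such that:
\begin{enumerate}[label=(\alph*)]
\item $z_v\in U(x,6\ell)$ whenever $v\in S\in\mc S(x,\ell)$;
\item $\sum_{S\in\mc S(x,\ell)}\kappa^{|S|}\le10^{-6}$;
\item for every integer $j\ge0$, each $(x,\ell)$-path on which $\rho\le5^{-j}\ell$ contains some $S\in\mc S(x,\ell)$ with $|S|\ge2^j$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\ell$ is smaller than all positive values of $\rho$, then by (\ref{eq step}) there is no $(x,\ell)$-path, and we take the empty family. So it suffices to construct $\mc S(x,\ell)$ from the families at scale $\ell':=\ell/5$.

Choose a set $Y$ of at most $625$ points such that the balls $U(y,\ell')$, $y\in Y$, cover $U(x,5\ell)$. Let $\mc S(x,\ell)$ consist of
\begin{itemize}
\item the singletons $\{v\}$ with $\ell'<\rho(v)\le\ell$ and $z_v\in U(x,6\ell)$;
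\item the unions $S_1\cup S_2$ with $S_i\in\mc S(y_i,\ell')$, where $y_1,y_2\in Y\cap U(x,23\ell')$ and $d(y_1,y_2)\ge13\ell'$.
\end{itemize}
Property (a) holds because $23\ell'+6\ell'\le6\ell$. By (a) at scale $\ell'$, the two parts of each union are disjoint.

The squares of the singletons lie in $U(x,7\ell)$, do not overlap and have area greater than $\ell^2/25$. So there are at most $196\cdot25=4900$ singletons, and
\[
\sum_{S\in\mc S(x,\ell)}\kappa^{|S|}\le4900\kappa+625^2\cdot(10^{-6})^2\le10^{-6}.
\]

To prove (c), stop the given path at its first vertex $w$ with $d(z_w,x)\ge4\ell$. By (\ref{eq step}), the points of the stopped path lie in $U(x,6\ell)$. If it has a vertex with $\rho>\ell'$, then $j=0$ and we use that singleton.

Otherwise $d(z_w,x)\le22\ell'$. Choose $y_1,y_2\in Y$ within distance $\ell'$ of $z_{v_0}$ and $z_w$, respectively. Both lie in $U(x,23\ell')$, and $d(z_{v_0},z_w)\ge15\ell'$ gives $d(y_1,y_2)\ge13\ell'$. The stopped path is a $(y_1,\ell')$-path, and its reversal is a $(y_2,\ell')$-path. By (c) at scale $\ell'$, it contains sets $S_i\in\mc S(y_i,\ell')$ with $|S_i|\ge2^{\max(j-1,0)}$. Their union is the required set.
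\end{proof}

\subsection{The core of the proof of Theorem \ref{thm finite}}

Define $\delta\in(0,1)$ by $1-e^{-3\delta}=\kappa/2$.

\begin{lem}\label{lem step}
There is an absolute constant $K\ge1$ with the following property. For every annular triple $(H,A,B)$ with extremal function $\rho$, every slow merging process on $H$ and every $s\in[0,\delta]$,
\begin{align}
\Ex[\Mod(\omega_s)]&\le K\Mod(H,A,B),\label{eq step mod}\\
\Prob[A\leftrightarrow B\text{ in }\omega_s]&\le K\sum_v\rho(v)^4.\label{eq step cross}
\end{align}
\end{lem}

\begin{proof}
Take the squares of Lemma \ref{lem tiling}. Let $v$ be a vertex with $\rho(v)>0$, and let $C$ be its cluster in $\omega_s$. If $v$ maximizes $\rho$ on $C$, put
\[
W_v:=\max_{u\in C}d(z_u,z_v)/\rho(v);
\]
otherwise put $W_v:=0$. If $W_v\ge4\cdot5^j$, then $C$ contains a $(z_v,5^j\rho(v))$-path on which $\rho\le\rho(v)$. By Lemma \ref{lem witness}(c), it then contains a set $S\in\mc S(z_v,5^j\rho(v))$ with $|S|\ge2^j$. Summing over these sets and using Lemmas \ref{lem coalescence} and \ref{lem witness}(b), we get
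\[
\Prob[W_v\ge4\cdot5^j]\le\sum_S(\kappa/2)^{|S|-1}\le\frac2\kappa\cdot2^{-2^j}\cdot10^{-6},\qquad j\ge0.
\]
Hence $\Ex[16(1+W_v)^4]\le K$ for an absolute constant $K$.

For a cluster $C$ of $\omega_s$, the set $\bigcup_{u\in C}I_u$ is an interval; let $\rho'(C)$ be its length. By Lemma \ref{lem tiling}(c) and (d), the function $\rho'$ is admissible for the contracted triple. If $\rho$ vanishes on $C$, then $\rho'(C)=0$. Otherwise, let $v$ maximize $\rho$ on $C$. All squares of $C$ lie in $U(z_v,(1+W_v)\rho(v))$, so $\rho'(C)\le2(1+W_v)\rho(v)$. Therefore
\[
\Ex\Bigl[\sum_C\rho'(C)^p\Bigr]\le K\sum_v\rho(v)^p,\qquad p\in\{2,4\}.
\]
The case $p=2$ gives (\ref{eq step mod}). The case $p=4$ gives (\ref{eq step cross}), because a cluster meeting both $A$ and $B$ has $\rho'(C)\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop modulus}]
The first inequality holds because $\Mod(\omega_t)\ge1$ when $A\leftrightarrow B$. For the second, let $u\ge0$ and $s\in[0,\delta]$, and condition on $\omega_u$. By Lemma \ref{lem closure}(ii) we may apply (\ref{eq step mod}) to the annular triple on $H/\omega_u$. This gives $\Ex[\Mod(\omega_{u+s})]\le K\,\Ex[\Mod(\omega_u)]$. Iterating, we obtain $\Ex[\Mod(\omega_t)]\le K^{\lceil t/\delta\rceil}\Mod(H,A,B)$, so $c_0:=\delta^{-1}\log K$ works.
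\end{proof}

\begin{proof}[Proof of Theorem \ref{thm finite}]
(i) Fix a vertex $o$ and $\epsilon>0$, and take $\rho$ as in the definition of parabolicity. Choose a ball around $o$ that contains the support of $\rho$, and add to it the finite components of its complement. The resulting set $\Lambda$ is finite and connected. Since $G$ is one-ended, its complement is infinite and connected.

Let $H$ be the subgraph induced by $\Lambda$, let $A:=\{o\}$, and let $B$ be the set of vertices of $\Lambda$ with a neighbour outside $\Lambda$. This triple is annular: $b$ arises by contracting a connected set outside $\Lambda$, and $a$ is a leaf. Every path in $\Gamma$ extends through the complement of $\Lambda$ to an infinite self-avoiding path. Hence $\rho$ is admissible and $\Mod(H,A,B)<\epsilon$. Lemma \ref{lem closure}(i) and Proposition \ref{prop modulus} give
\begin{equation}\label{eq escape}
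\Prob[A\leftrightarrow B\text{ in }\omega_t\cap E(H)]\le e^{c_0(1+t)}\epsilon.
\end{equation}
The event in (\ref{eq escape}) occurs if the cluster of $o$ in $\omega_t$ is infinite. Let $\epsilon\downarrow0$, and take the union over all $o$ and all integers $t$.

(ii) We may assume $r\le1$. Enumerate the edges of $G$. Put $\lambda(\omega,e):=r(C,D)$ if $e$ is the first edge joining two distinct finite clusters $C,D$ of $\omega$, and $\lambda(\omega,e):=0$ otherwise. Let $G_n$ be finite induced subgraphs increasing to $G$. Let $\Prob_n$ be the law of $(T_e)_{e\in E}$ for the Markov chain that opens each $e\in E(G_n)$ at rate $\lambda(\omega,e)$. These chains are slow merging processes on $G$. As $[0,\infty]^E$ is compact, a subsequence of $(\Prob_n)$ has a weak limit $\Prob$.

All rates are at most $1$. So for $e\ne f$ and $\epsilon>0$,
\[
\Prob_n[\,|T_e-t|<\epsilon\,]\le2\epsilon,\qquad \Prob_n[\,T_e,T_f<\infty,\ |T_e-T_f|<\epsilon\,]\le2\epsilon.
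\]
These events are open. Hence under $\Prob$ no $T_e$ has an atom in $[0,\infty)$, and [SINGLE] holds. The bound (\ref{eq escape}) involves only finitely many edges, so it passes to the limit, and $\Prob$-almost surely all clusters are finite at all times.

Let $s<t$ and let $\Phi$ be a continuous function of $(T_f\wedge s)_{f\in E}$. The bounded random variable
\[
\Phi\cdot\Bigl(1_{\{s<T_e\le t\}}-\int_s^t\lambda(\omega_u,e)\,du\Bigr)
\]
has mean zero under $\Prob_n$ as soon as $e\in E(G_n)$. It is $\Prob$-almost surely continuous as a function of $(T_f)$, because $\lambda(\cdot,e)$ is locally constant at configurations with finite clusters. So it has mean zero under $\Prob$ as well. Thus [RATES] holds in the natural filtration with $\lambda_t(e)=\lambda(\omega_t,e)$, and $\Prob$ is the law of an empire process with rate function $r$.
\end{proof}

\section{Proof of Theorem \ref{thm decay}}\label{sec decay}

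We again advance in time steps of length $\delta$. If clusters have exponential tails at time $t$, then the extremal function of a large contracted annulus is uniformly small, and (\ref{eq step cross}) shows that this annulus is rarely crossed at time $t+\delta$. To return to exponential tails we need a substitute for independence.

\begin{lem}\label{lem product}
Let $H_1,\ldots,H_k$ be vertex-disjoint finite subgraphs of $G$, and let $\mc E_i$ be a family of subsets of $E(H_i)$. Let $p_i$ be the supremum of $\Prob[\omega_t\in\mc E_i]$ over all slow merging processes on $H_i$. Then every slow merging process on $G$ satisfies
\[
\Prob[\omega_t\cap E(H_i)\in\mc E_i\text{ for all }i]\le p_1\cdots p_k.
\]
\end{lem}

\begin{proof}
For $\xi\subset E(H_i)$ and $0\le s\le t$, define $u_i(s,\xi)$ by $u_i(t,\cdot)=1_{\mc E_i}$ and the finite Lipschitz system
\[
-\partial_su_i(s,\xi)=\sum_{\{C,D\}}\ \max_{e\text{ joins }C\text{ and }D}\bigl(u_i(s,\xi\cup\{e\})-u_i(s,\xi)\bigr)^+.
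\]
Here the sum runs over the edges of $H_i/\xi$. Along every slow merging process on $H_i$, the drift of $u_i$ is non-positive. The drift vanishes for the Markov chain that opens one maximizing edge of each pair $\{C,D\}$ at rate $1$ whenever the maximum is positive. Starting this chain at $(s,\xi)$ shows $0\le u_i\le1$, and starting it at $(0,\emptyset)$ shows $u_i(0,\emptyset)=p_i$.

By Lemma \ref{lem closure}(i), the processes $u_i(s,\omega_s\cap E(H_i))$ are non-negative supermartingales. They have finite variation and, by [SINGLE], no common jumps. Integration by parts shows that their product is a supermartingale. Compare its values at times $0$ and $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm decay}]
By Lemma \ref{lem closure}(i) it suffices to consider $\mb L$ itself. Let $q_t(n)$ be the supremum of $\Prob[R_t(x)\ge n]$ over all slow merging processes on $\mb L$. It does not depend on $x$, it is non-decreasing in $t$, and $q_0(n)=0$ for $n\ge1$. So we assume that $q:=q_t$ decays exponentially and prove the same for $q_{t+\delta}$. All estimates below are uniform over slow processes.

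Write $\Lambda_n(x):=\{y\in\mb Z^2:|y-x|\le n\}$ and $\Lambda_n:=\Lambda_n(0)$. Let $k,s\ge3$ be integers, to be chosen later, and put $L:=ks$. Let $H$ be the subgraph induced by $\Lambda_{3L}\setminus\Lambda_{L-1}$. Let $A$ be the set of its vertices with a neighbour in $\Lambda_{L-1}$, and $B$ the set of those with a neighbour outside $\Lambda_{3L}$. This triple is annular. The constant function $1/(2L)$ is admissible, so $\Mod(H,A,B)\le13$. Let $m_t$ and $\rho_t$ be the modulus and the extremal function of the triple contracted along $\omega_t\cap E(H)$.

\emph{Step 1: A law of large numbers at time $t$.} Put
\[
w(y):=(2R_t(y)+2)^2=\sum_{n\ge0}(8n+4)1_{\{R_t(y)\ge n\}},\qquad K_0:=\sum_{n\ge0}(8n+4)q(n)<\infty.
\]
Let $Z$ be a square of $s\times s$ sites, let $\bar w(Z)$ be the average of $w$ over $Z$, and let $F_n$ be the fraction of sites $y\in Z$ with $R_t(y)\ge n$. The event $\{R_t(y)\ge n\}$ depends only on the edges in $\Lambda_n(y)$. Expanding $F_n^j$ and applying Lemma \ref{lem product} to the tuples of sites whose boxes are disjoint, we get for all $j\in\mb N$
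\[
\Ex[F_n^j]\le\min\bigl\{q(n),\ q(n)^j+j^2(4n+1)^2s^{-2}\bigr\}.
\]
By Minkowski's inequality and dominated convergence, $\Ex[\bar w(Z)^j]^{1/j}\le K_0+o(1)$ as $s\to\infty$. Hence $\Prob[\bar w(Z)>2K_0]\le2^{-j}+o(1)$. Since $j$ is arbitrary, this probability tends to $0$.

Divide $\mb Z^2$ into a grid of such squares. Let $\mc G$ be the event that $\bar w(Z)\le2K_0$ for all grid squares meeting $\Lambda_{3L}$ and that $R_t(y)+1\le s/2$ for all $y\in\Lambda_{3L}$. For fixed $k$, the above estimate and the exponential decay of $q$ give $\Prob[\mc G]\to1$ as $s\to\infty$.

\emph{Step 2: The extremal function is small.} We claim that on $\mc G$,
\begin{equation}\label{eq small}
\max_C\rho_t(C)^2\le K_1m_t/\log k,
\end{equation}
where $C$ runs over the clusters of $\omega_t\cap E(H)$ and $K_1$ depends only on $K_0$. Fix such a cluster $C_0$ and a site $x\in C_0$, and put
\[
f(y):=\frac{1}{\log k}\log\frac{\min\{\max(|y-x|,s),L\}}{s}.
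\]
Let $\sigma(C)$ be the oscillation of $f$ on the set of sites within distance $1$ of $C$. Consider a path of clusters from $A$ to $B$ that passes through $C_0$. It contains $x$, where $f=0$. Since $A$ and $B$ are at distance $2L$, it also contains a site where $f=1$. So the sum of $\sigma$ along it is at least $1$. With the weights (\ref{eq mu}) of the contracted triple, we obtain
\[
\rho_t(C_0)=\sum_{\gamma\ni C_0}\mu(\gamma)\le\sum_\gamma\mu(\gamma)\sum_{C\in\gamma}\sigma(C)=\sum_C\rho_t(C)\sigma(C)\le\Bigl(m_t\sum_C\sigma(C)^2\Bigr)^{1/2}.
\]
If $y\in C$, then all sites within distance $1$ of $C$ lie in $\Lambda_{R_t(y)+1}(y)\subset\Lambda_{s/2}(y)$. Therefore
\[
\sigma(C)\le\frac{2\sqrt{w(y)}}{\max(|y-x|,s)\log k}.
\]
At most $8i$ grid squares are $i\ge1$ grid steps away from the square of $x$, and on them $\max(|y-x|,s)\ge s\max(i-1,1)$. Summing square by square gives
\[
\sum_C\sigma(C)^2\le\frac{8K_0}{(\log k)^2}\Bigl(1+\sum_{i=1}^{6k+1}\frac{8i}{\max(i-1,1)^2}\Bigr)\le\frac{K_1}{\log k},
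\]
which proves (\ref{eq small}).

\emph{Step 3: Crossing one annulus.} Let $M>0$. On $\mc G\cap\{m_t\le M\}$, the bound (\ref{eq small}) gives $\sum_C\rho_t(C)^4\le K_1M^2/\log k$. We condition on $\omega_t\cap E(H)$ and apply Lemma \ref{lem closure}(ii) and (\ref{eq step cross}). Bounding $\Prob[m_t>M]$ by Proposition \ref{prop modulus}, we arrive at
\[
\Prob[A\leftrightarrow B\text{ in }\omega_{t+\delta}\cap E(H)]\le\frac{13e^{c_0(1+t)}}{M}+\frac{KK_1M^2}{\log k}+1-\Prob[\mc G].
\]
Choose first $M$, then $k$ and then $s$ so large that the right-hand side is at most $16^{-49}$ for all slow processes. This fixes $L$.

\emph{Step 4: Crossing many annuli.} Call $z\in L\mb Z^2$ crossed if $z+A\leftrightarrow z+B$ in $\omega_{t+\delta}\cap E(z+H)$. Suppose that $R_{t+\delta}(0)\ge n>6L$, and take an open path from $0$ to distance $n$. Round each of its sites to a nearest point $z$ of $L\mb Z^2$. Each such $z$ is crossed, since the path visits $\Lambda_{L-1}(z)$ and is not contained in $\Lambda_{3L}(z)$.

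We thus find a self-avoiding path of $N:=\lfloor n/L\rfloor$ crossed points in $L\mb Z^2$, starting at $0$, with diagonal steps allowed. There are at most $8^N$ possible paths. On each of them at least $N/49$ points are congruent modulo $7L\mb Z^2$, and the annuli of these points are disjoint. By Lemma \ref{lem product} and Step 3,
\[
q_{t+\delta}(n)\le8^N(16^{-49})^{N/49}=2^{-N}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm power}}\label{sec power}

We use a contour argument in which only a sparse subset of each contour is tested. The subsets are dyadic embeddings of the kind used by B.\ R\'ath \cite{Rath} for random interlacements. They are so spread out that a pair of empires which is separated by many of the tested edges must merge at a high rate.

Identify the edges of the square lattice with their midpoints, and let $U(x,s)$ now denote a ball in $\mb R^2$ for the maximum norm. Fix an integer $M\ge5$ with $M^\alpha\ge2$. An \textbf{$(x,j)$-chain} is a sequence of edges, consecutive ones at distance at most $1$, that starts in $U(x,M^j)$ and ends at distance at least $4M^j$ from $x$.

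\emph{Step 1: The test sets.} Let $\mc T_0(x)$ consist of the singletons $\{e\}$ with $e\in U(x,1)$; there are at most $18$ of them. For $j\ge1$, cover $U(x,5M^j)$ by $25M^2$ balls of radius $M^{j-1}$. Let $\mc T_j(x)$ consist of the unions $S_1\cup S_2$ with $S_i\in\mc T_{j-1}(y_i)$, where $y_1,y_2$ are centres of these balls such that
\[
|y_1-y_2|\ge13M^{j-1},\qquad|y_i-x|\le4M^j+2M^{j-1}.
\]
Induction on $j$ shows the following.
\begin{enumerate}[label=(\alph*)]
\item Every $S\in\mc T_j(x)$ lies in $U(x,6M^j)$ and has $2^j$ elements. For $j\ge1$ its two halves are at distance at least $M^{j-1}$.
\item $|\mc T_j(x)|\le(18\beta)^{2^j}$ with $\beta:=625M^4$. Indeed, the maximal sizes $n_j$ of these families satisfy $\beta n_j\le(\beta n_{j-1})^2$.
\item Every $(x,j)$-chain contains a member of $\mc T_j(x)$. For $j\ge1$, stop the chain when it first reaches distance $4M^j$ from $x$, and take centres $y_1,y_2$ within $M^{j-1}$ of its two ends. They satisfy the displayed conditions, since $3M-2\ge13$. The stopped chain is a $(y_1,j-1)$-chain and its reversal is a $(y_2,j-1)$-chain.
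\end{enumerate}

\emph{Step 2: A test set is unlikely to survive.} Call an edge \textbf{separating} at time $t$ if its endpoints lie in distinct clusters of $\omega_t$. Let $\mc F$ be the event that all clusters of $\omega_T$ are finite. We claim that for $S\in\mc T_j(x)$,
\begin{equation}\label{eq survive}
\Prob[\mc F,\ \text{all edges of }S\text{ are separating at time }T]\le e^{-T2^j/2}.
\end{equation}
Suppose that exactly $n\ge1$ edges of $S$ join the finite clusters $C$ and $D$. If $n=1$, then $r(C,D)\ge1$. If $n\ge2$, take the smallest set in the recursive decomposition of $S$ that contains these $n$ edges, and let $i$ be its level. Then $2^i\ge n$, and by (a) two of the edges are at distance at least $M^{i-1}$. So both $C$ and $D$ have diameter at least $M^{i-1}-1$, and hence at least $M^{i-1}$ vertices. In both cases $r(C,D)\ge n/2$, because $M^{\alpha(i-1)}\ge2^{i-1}$.

Let $N_t$ count the mergers up to time $t$ of two finite clusters joined by an edge of $S$, and let $\Theta_t$ be the intensity of this counting process. On the event in (\ref{eq survive}) we have $N_T=0$, and summing the last bound over the pairs $\{C,D\}$ gives $\Theta_t\ge|S|/2$ for almost all $t\le T$. The process $1_{\{N_t=0\}}\exp(\int_0^t\Theta_s\,ds)$ is a non-negative local martingale starting at $1$. Markov's inequality now gives (\ref{eq survive}).

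\emph{Step 3: The contour argument.} Put $T:=2+2\log(18\beta)$. By (b), (c) and (\ref{eq survive}),
\[
\Prob[\mc F,\ \text{some }(x,j)\text{-chain is separating at time }T]\le e^{-2^j}.
\]
Let $n\ge4$. On $\mc F$, the clusters of $\omega_T$ meeting $[-n,n]^2$ form a finite connected set. Its outer edge boundary is dual to a circuit around $[-n,n]^2$ and consists of separating edges. This boundary contains the edge with midpoint $x_k:=(k+\frac12,0)$ for some $k\ge n$, and also an edge on the negative horizontal axis. It therefore contains an $(x_k,j(k))$-chain, where $j(k)$ is the largest integer with $4M^{j(k)}\le k$. Hence
\[
\Prob[\mc F]\le\sum_{k\ge n}\exp\bigl(-2^{j(k)}\bigr).
\]
Since $2^{j(k)}$ grows like a positive power of $k$, the right-hand side tends to $0$ as $n\to\infty$. Thus $\Prob[\mc F]=0$. \qed

\begin{thebibliography}{BSST40}

\bibitem[Ald]{Ald} D.\ J.\ Aldous. Empires and percolation. Open problem page, \url{https://www.stat.berkeley.edu/~aldous/Research/OP/empires.html}.

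\bibitem[AOZ10]{AOZ} D.\ J.\ Aldous, J.\ R.\ Ong and W.\ Zhou. Empires and percolation: stochastic merging of adjacent regions. \emph{J.\ Phys.\ A} 43, 025001, 2010.

\bibitem[BB04]{BB} J.\ van den Berg and R.\ Brouwer. Self-destructive percolation. \emph{Random Structures Algorithms} 24, 480--501, 2004.

\bibitem[BSST40]{BSST} R.\ L.\ Brooks, C.\ A.\ B.\ Smith, A.\ H.\ Stone and W.\ T.\ Tutte. The dissection of rectangles into squares. \emph{Duke Math.\ J.} 7, 312--340, 1940.

\bibitem[CFP94]{CFP} J.\ W.\ Cannon, W.\ J.\ Floyd and W.\ R.\ Parry. Squaring rectangles: the finite Riemann mapping theorem. \emph{Contemp.\ Math.} 169, 133--212, 1994.

\bibitem[Gra14]{Graf} R.\ Graf. Self-destructive percolation as a limit of forest-fire models on regular rooted trees. arXiv preprint, April 2014.

\bibitem[HS95]{HS} Z.-X.\ He and O.\ Schramm. Hyperbolic and parabolic packings. \emph{Discrete Comput.\ Geom.} 14, 123--149, 1995.

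\bibitem[Pel20]{Pel} R.\ Peled. On the site percolation threshold of circle packings and planar graphs. arXiv:2001.10855, 2020.

\bibitem[R\'at15]{Rath} B.\ R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron.\ Commun.\ Probab.} 20, no.\ 3, 2015.

\bibitem[Sch93]{Sch} O.\ Schramm. Square tilings with prescribed combinatorics. \emph{Israel J.\ Math.} 84, 97--118, 1993.

\end{thebibliography}

\end{document}
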